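\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\def\pr{{\bf P}}
\def\ex{{\bf E}}
\def\eps{\epsilon}
\def\Gf{G_{\rm final}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\F{{\cal F}}
\def\HH{{\cal H}}
\def\sB{{\sf B}}
\def\sT{{\sf T}}
\def\sK{{\sf K}}
\def\zero{{\bf 0}}
\def\one{{\bf 1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The distance of the random graph $d$-process from uniformity, via hidden colourings of balls in bins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wormald conjectured that the final graph of the random $d$-process is contiguous to the uniformly random $d$-regular graph. Harangi and M\'arton have refuted this for $d\ge31$. For every fixed $d$ we give a variational formula for the exponential rate at which the two models separate. The rate vanishes exactly when the models can be coupled to differ in $o(n)$ edges. We also show that the two models always have asymptotically the same independence number and maximum cut.

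The main step is a proof of the replica-symmetric formula for the entropy of a hidden colouring of balls in bins, with no convexity hypothesis. It also yields the limiting mutual information of the sparse stochastic block model for any number of communities and any positive connection matrix, including the assortative case.
\end{abstract}

\section{Introduction}\label{s:intro}

Fix $d\ge2$, let $dn$ be even and put $N=dn/2$. The \emph{$d$-process} is the greedy way to build a $d$-regular graph on $n$ vertices: while there are two non-adjacent vertices of degree below $d$, one such pair is selected uniformly and joined. The process \emph{saturates} if its final graph $\Gf$ is $d$-regular. Ruci\'nski and Wormald~\cite{RW92} proved that this happens asymptotically almost surely (a.a.s.), and in~\cite{RW23} they found the failure probability to be asymptotic to $(d-1)/\log n$.

The central question is then which regular graph is produced. Let $P_n$ be the law of $\Gf$ given saturation, and $U_n$ the uniform law on $d$-regular graphs. Wormald~\cite[Conjecture~6.3]{W99} conjectured that $P_n$ and $U_n$ are contiguous, and the problem is recalled in~\cite{RW23}. Molloy, Surya and Warnke~\cite{MSW} disproved the analogue for degree sequences that are not nearly regular. Very recently, the conjecture itself was refuted by counting cycles of a suitable length.

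\begin{theorem}[\cite{HM}]
For fixed $d\ge31$, the laws $P_n$ and $U_n$ are asymptotically singular.
\end{theorem}

This leaves the questions of how far apart the models are, and of which results on random regular graphs remain true for $\Gf$. We address both, for every $d$.

We need some definitions. Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $D(\cdot\|\cdot)$, and logarithms are natural. Let $X$ be a random element of a finite set $\Omega$, with a positive distribution $p$. A \emph{channel} is a rule that produces a random output $Y$ from $X$. We identify a channel with the law $\pi$ of the posterior distribution $\pr(X\in\cdot\mid Y)$, and write $Y^\pi$ for its output. Thus the channels are the probability measures with mean $p$ on the simplex of distributions on $\Omega$. Separate applications of channels always use independent randomness.

Let $(X_1,\dots,X_d)$ have an exchangeable law $\mu$ on $\Omega^d$ with marginals $p$, and let $Y_i$ be the output of $\pi$ applied to $X_i$. Call $\pi$ \emph{self-consistent} if the channel from $X_1$ to $(Y_2,\dots,Y_d)$ is again $\pi$. Define
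\begin{equation}\label{Phi}
\Phi(\mu)=\max_{\pi\text{ self-consistent}}\bigg\{\sum_{j=2}^d I(Y_j;Y_1,\dots,Y_{j-1})-\frac d2\, I(Y_d;Y_1,\dots,Y_{d-1})\bigg\}.
\end{equation}
The channel with constant output shows that $\Phi(\mu)\ge0$.

Now let $\tau_1,\dots,\tau_d$ be the first $d$ points of a Poisson process of rate 1, listed in uniformly random order, and let $\Lambda$ be the distribution function of $\tau_1$. For $q\ge2$, let $\mu_q$ be the law of $(\lceil q\Lambda(\tau_i)\rceil)_{i\le d}$ on $[q]^d$.

\begin{theorem}\label{t:main}
Fix $d\ge2$. The limit $\Phi_d=\lim_{q\to\infty}\Phi(\mu_q)$ exists, and $\Phi_d=\Phi(\mu_q)+O(q^{-1/2}\log^{3/2}q)$. If $G$ has law $P_n$, then
$$
\frac1n\log\frac{P_n(G)}{U_n(G)}\longrightarrow\Phi_d\qquad\mbox{in }L^1.
$$
In particular, $D(P_n\|U_n)=(\Phi_d+o(1))n$.
\end{theorem}

This gives a best possible principle for transferring exponential bounds from the uniform model, together with a dichotomy.

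\begin{corollary}\label{c:main} Fix $d\ge2$.
\begin{enumerate}[(i)]
\item A property that fails under $U_n$ with probability at most $e^{-cn}$, where $c>\Phi_d$, holds a.a.s.\ for $\Gf$. This is false for every $c<\Phi_d$.
\item If $\Phi_d=0$, then $P_n$ and $U_n$ have a coupling $(G,G')$ with $\ex|G\triangle G'|=o(n)$.
\item If $\Phi_d>0$, then every coupling has $\ex|G\triangle G'|=\Omega(n)$.
\item $\Phi_2=0$, and $\Phi_d>0$ for all sufficiently large $d$.
\end{enumerate}
\end{corollary}

Even when $\Phi_d>0$, part of the conjecture survives. Call a multigraph parameter $f$ \emph{concave} if it is additive over disjoint unions, its increments $\Delta_{uv}=f(G+uv)-f(G)$ are uniformly bounded, and $\sum_{u,v}z_uz_v\Delta_{uv}\le0$ whenever $\sum_uz_u=0$. Examples are the independence number and the maximum size of a cut. Extending~\cite{BGT}, Salez~\cite{Sal} proved that $f/n$ converges in probability to a constant $f_d$ in the $d$-regular pairing model, and hence under $U_n$.

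\begin{theorem}\label{t:concave}
For every $d\ge2$ and every concave parameter $f$, we have $f(\Gf)/n\to f_d$ in probability.
\end{theorem}

The obstacle to Theorem~\ref{t:main} is a known one. Vertices that saturate late tend to be adjacent, so $\Gf$ resembles an \emph{assortative} block model with hidden communities. Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ} predicted that the information in such a model is given by the best fixed point of belief propagation. Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a~\cite{CKPZ} proved a variational formula under a convexity hypothesis, which was extended to prescribed degrees in~\cite{CHL}. That hypothesis covers the disassortative case but not the assortative one. Two symmetric communities were settled in~\cite{ACGP,YP} through uniqueness of the nontrivial fixed point, an approach which breaks down for many communities~\cite{GP}. Dominguez and Mourrat obtained a one-sided bound from a Hamilton--Jacobi equation~\cite{DM1}, and a representation of the limit, assuming that it exists, by an unspecified fixed point~\cite{DM2}.

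Our argument removes the convexity hypothesis, so it settles the block model as well. Let $K$ be a symmetric matrix indexed by $\Omega$ with positive entries. Give $n$ vertices independent types $\sigma_v$ with law $p$, and form $G$ by joining each pair $uv$ independently with probability $K(\sigma_u,\sigma_v)/n$. For a channel $\pi$, define the channel $\sK\pi$ as follows. On input $x$, create for each $y$ an independent Poisson number, with mean $K(x,y)p(y)$, of children of type $y$. Apply $\pi$ to the type of each child, and report the multiset of outputs. Let $\one$ be the channel that reveals its input, and put
$$
\kappa(\pi,\rho)=\iint (z^{\top}Kz')\log(z^{\top}Kz')\,\pi(dz)\rho(dz').
$$

\begin{theorem}\label{t:sbm}
For all such $p$ and $K$,
$$
\lim_{n\to\infty}\frac{I(\sigma;G)}n=\min_{\pi=\sK\pi}\Big\{I(X;Y^\pi)+\tfrac12\kappa(\one,\one)-\kappa(\one,\pi)+\tfrac12\kappa(\pi,\pi)\Big\}.
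$$
\end{theorem}

\subsection{The hidden colouring model}

Theorems~\ref{t:main} and~\ref{t:sbm} both come from the following model. Fix $d,k\ge2$ and $\mu$ as above. Fix also a \emph{test}, that is, a random map from $\Omega^k$ to a finite set, such that permuting the inputs only relabels the outcomes. There are $n$ bins with $d$ balls each. The balls of bin $v$ receive a colour vector $\sigma_v$ with law $\mu$, independently for different bins. We choose $m$ disjoint $k$-tuples of balls uniformly at random and apply the test to each. Also, each bin is \emph{opened} independently with probability $\xi$. The \emph{data} $\D$ consist of the tuples, the outcomes, and the colours in the opened bins.

We associate some functions of channels with this model. First,
$$\ip{\pi,\rho}=H(X\mid Y^\pi,Y^\rho).$$
For a bin with colours $X_1,\dots,X_d$, let $O$ be its colour vector if it is opened, and a dummy symbol otherwise. If $Y_i$ is the output of $\rho_i$ on $X_i$, put
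$$\Psi(\rho_1,\dots,\rho_d)=H(X_1,\dots,X_d\mid O,Y_1,\dots,Y_d),$$
and let $\sB(\rho_2,\dots,\rho_d)$ be the channel from $X_1$ to $(O,Y_2,\dots,Y_d)$. For a test with outcome $Z$ and \emph{independent} inputs $X_1,\dots,X_k$ of law $p$, let $Y_i$ be the output of $\pi_i$ on $X_i$. Put
$$A(\pi_1,\dots,\pi_k)=H(X_1,\dots,X_k\mid Z,Y_1,\dots,Y_k),$$
and let $\sT(\pi_2,\dots,\pi_k)$ be the channel from $X_1$ to $(Z,Y_2,\dots,Y_k)$. When all arguments are equal we write just one of them.

\begin{theorem}\label{t:general}
For fixed $0\le\xi<1$ and $m=\lfloor dn/k\rfloor$,
$$
\lim_{n\to\infty}\frac{H(\sigma\mid\D)}n=\max_{\pi=\sB\sT\pi}\Big\{\Psi(\sT\pi)+\frac dkA(\pi)-d\ip{\pi,\sT\pi}\Big\}.
$$
\end{theorem}

The upper bound follows the scheme of Aizenman, Sims and Starr~\cite{ASS}, as in~\cite{CKPZ,DM2}. The new part is the lower bound. It is an adaptive interpolation in the sense of Barbier and Macris~\cite{BM}, arranged as a comparison argument for a Hamilton--Jacobi equation (cf.~\cite{DM1}). Convexity of $A$ is normally used to apply Jensen's inequality to the fluctuating state of the system. We show that, if $\xi$ is slightly randomised, the state fluctuates only along a chain of increasingly informative channels. Along such a chain, Jensen's inequality holds for \emph{every} test.

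Sections~\ref{s:channels}--\ref{s:entropy} prove Theorem~\ref{t:general}. Sections~\ref{s:pairings} and~\ref{s:process} apply it to the $d$-process. Section~\ref{s:sbm}, which does not depend on those two, treats the block model.

\section{Ordered channels and fixed points}\label{s:channels}

The set $\C$ of channels is convex and compact in the weak topology. A convex combination corresponds to picking one of the channels at random and disclosing the pick. Write $\pi\preceq\pi'$ if the output of $\pi$ can be simulated from that of $\pi'$. By Blackwell's theorem~\cite{Bl}, this holds if and only if $\int\phi\,d\pi\le\int\phi\,d\pi'$ for all continuous convex $\phi$. So $\preceq$ is a closed partial order that respects convex combinations, and monotone sequences converge. The greatest element is $\one$, and the least is the constant channel $\zero$.

The functions $\ip{\cdot,\cdot}$, $\Psi$, $A$, $\sB$ and $\sT$ are symmetric, continuous, and affine in each argument. We extend them linearly to differences of channels. The maps $\sB$ and $\sT$ are increasing, and $\ip{\pi,\one}=0$. Split off $X_1$ by the chain rule for entropy. Given $X_1$, the output $Y_1$ is irrelevant to the other inputs, and so
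\begin{equation}\label{chain}
\begin{split}
\Psi(\rho-\rho',\rho_2,\dots,\rho_d)&=\ip{\rho-\rho',\sB(\rho_2,\dots,\rho_d)},\\
A(\pi-\pi',\pi_2,\dots,\pi_k)&=\ip{\pi-\pi',\sT(\pi_2,\dots,\pi_k)}.
\end{split}
\end{equation}

\begin{lemma}\label{l:order}
\begin{enumerate}[(i)]
\item If $\pi\preceq\pi'$ and $\rho\preceq\rho'$, then $\ip{\pi'-\pi,\rho'-\rho}\ge0$.
\item If the channel $\nu(\xi)$ increases with the real random variable $\xi$, then $\ex A(\nu(\xi))\ge A(\ex\nu(\xi))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $Y',W'$ be the outputs of $\pi',\rho'$ on $X$. We may assume that they include simulated outputs $Y,W$ of $\pi,\rho$. Since $Y'$ and $W'$ are independent given $X$,
$$
\ip{\pi'-\pi,\rho'-\rho}=I(X;W'\mid W,Y)-I(X;W'\mid W,Y')=I(Y';W'\mid Y,W)\ge0.
$$

(ii) Let $\bar\nu=\ex\nu(\xi)$. Let $a_j$ be the expectation of $A$ with $j$ arguments equal to $\nu(\xi)$ and the others equal to $\bar\nu$. By~\eqref{chain}, $a_j-a_{j-1}=\ex\ip{\nu(\xi)-\bar\nu,\rho(\xi)}$ for some increasing $\rho(\xi)$. If $\xi'$ is an independent copy of $\xi$, this equals $\frac12\ex\ip{\nu(\xi)-\nu(\xi'),\rho(\xi)-\rho(\xi')}$, which is nonnegative by (i). Hence $a_k\ge a_0$.
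\end{proof}

We will interpolate through systems in which only a proportion $t$ of the balls are tested, and the others are observed through a channel $h$. For $0\le t\le1$ and $h\in\C$, put
\begin{align*}
S_{t,h}\pi&=\sB\big(t\sT\pi+(1-t)h\big),\\
\F_{t,h}(\pi)&=\Psi\big(t\sT\pi+(1-t)h\big)+td\Big(\frac1kA(\pi)-\ip{\pi,\sT\pi}\Big),\\
V(t,h)&=\max\{\F_{t,h}(\pi):S_{t,h}\pi=\pi\}.
\end{align*}
Fixed points exist, since the iterates of $\zero$ increase. By compactness, $V$ is upper semicontinuous in $(t,h,\xi)$. The maximum in Theorem~\ref{t:general} is $V(1,\zero)$.

For binary symmetric channels, the next lemma is familiar from coding theory~\cite{KYMP}.

\begin{lemma}\label{l:flow}
Let $S=S_{t,h}$ and $\F=\F_{t,h}$. If $S\pi\succeq\pi$, then there is a fixed point $\pi^*\succeq\pi$ with $\F(\pi^*)\ge\F(\pi)$. If $S\pi\preceq\pi$, then there is a fixed point $\pi^*\preceq\pi$ with $\F(\pi^*)\ge\F(\pi)$.
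\end{lemma}
\begin{proof}
The iterates of $\pi$ converge monotonically to a fixed point, so it suffices to show that $\F(S\pi)\ge\F(\pi)$. Put $\pi_s=(1-s)\pi+sS\pi$. By~\eqref{chain},
$$
\frac{\partial}{\partial s}\F(\pi_s)=td(k-1)\big\langle S\pi_s-\pi_s,\ \sT(S\pi,\pi_s,\dots,\pi_s)-\sT(\pi,\pi_s,\dots,\pi_s)\big\rangle .
$$
In the first case $S\pi_s\succeq S\pi\succeq\pi_s$, so the derivative is nonnegative by Lemma~\ref{l:order}(i). In the second case both differences change direction, and the conclusion is the same.
\end{proof}

Suppose that $t>0$, and that we replace the tests on a proportion $\delta$ of the balls by a channel $\rho$. This takes $(t,h)$ to
\begin{equation}\label{move}
(t-\delta,h^\rho_\delta),\qquad h^\rho_\delta=\frac{(1-t)h+\delta\rho}{1-t+\delta}.
\end{equation}
A fixed point may disappear under a perturbation. Nevertheless, we can bound the change in $V$.

\begin{lemma}\label{l:move}
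For every $0<t\le1$ and $h\in\C$ there is a channel $\pi$ such that, for every $\rho\in\C$, as $\delta\downarrow0$,
$$
V(t-\delta,h_\delta^\rho)\ge V(t,h)+\delta d\Big(\ip{\pi,\rho}-\frac1kA(\pi)\Big)-o(\delta).
$$
\end{lemma}
\begin{proof}
Write $S,\F$ for the maps at $(t,h)$, and $S^\rho,\F^\rho$ for those at $(t-\delta,h^\rho_\delta)$. Note that $S^\one\nu\succeq S\nu$ and $S^\one\nu\succeq S^\rho\nu$ for all $\nu$. By~\eqref{chain}, uniformly in $\nu$ and $\rho$,
\begin{equation}\label{expand}
\F^\rho(\nu)=\F(\nu)+\delta d\Big(\ip{S\nu,\rho}-\frac1kA(\nu)+\ip{\nu-S\nu,\sT\nu}\Big)+O(\delta^2).
\end{equation}
Among the fixed points attaining $V(t,h)$, choose $\pi$ to maximise $\int\|z\|_2^2\,\pi(dz)$. By strict convexity, no other such fixed point lies above $\pi$.

As $S^\one\pi\succeq\pi$, Lemma~\ref{l:flow} gives a fixed point $\pi_\delta\succeq\pi$ of $S^\one$ with $\F^\one(\pi_\delta)\ge\F^\one(\pi)$. Any limit point of $\pi_\delta$ as $\delta\to0$ is a fixed point of $S$ that lies above $\pi$ and attains $V(t,h)$. Hence $\pi_\delta\to\pi$.

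Since $S^\rho\pi_\delta\preceq S^\one\pi_\delta=\pi_\delta$, the second part of Lemma~\ref{l:flow} and~\eqref{expand} give
\begin{align*}
V(t-\delta,h^\rho_\delta)\ge\F^\rho(\pi_\delta)&=\F^\one(\pi_\delta)+\delta d\ip{S\pi_\delta,\rho}+O(\delta^2)\\
&\ge\F^\one(\pi)+\delta d\ip{\pi,\rho}-o(\delta).
\end{align*}
Finally, $\F^\one(\pi)=V(t,h)-\delta dA(\pi)/k+O(\delta^2)$ by~\eqref{expand}.
\end{proof}

\section{Asymptotic independence of blank balls}\label{s:blank}

Fix $t_1<1$, $0<\beta\le1$, and a finite set $\Gamma$ of distributions on $\Omega$ containing $p$. Let $\C'$ be the compact convex set of channels $h=\beta\zero+(1-\beta)h'$ with $h'$ supported on $\Gamma$.

For $h\in\C'$ and $km\le t_1dn$, the \emph{system} $(n,m,h,\xi)$ is the hidden colouring model with some additional data. Each untested ball is independently declared \emph{blank} with probability $\beta$, and is otherwise observed through $h'$, with output in $\Gamma$. We ignore the exponentially unlikely event that fewer than half the expected number of balls are blank. All estimates in this section are uniform in $m$, $h$ and $\xi$.

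Let $\nu=\nu(\xi)$ be the channel from the colour of a uniformly random blank ball to the data and the identity of that ball. It increases with $\xi$. The function
$$g(\xi)=\frac1n\sum_vH(\sigma_v\mid\D)$$
is bounded and decreasing. Put $\delta=n^{-1/6}$, and call $\xi\le1-\delta$ \emph{good} if $g(\xi)-g(\xi+\delta)\le\sqrt\delta$. The integral of this difference over $\xi$ is $O(\delta)$. So, for each $(n,m,h)$, the values of $\xi$ that are not good have measure $O(\sqrt\delta)$.

We first show that, for good $\xi$, a small amount of arbitrary advice does not help to guess a typical colour. This is a variant of the pinning lemma~\cite{Mon,CKPZ}.

\begin{lemma}\label{l:advice}
Let $\xi$ be good, and let $W$ be any random variable, defined jointly with $(\sigma,\D)$, with $H(W\mid\D)\le n^{2/3}$. Then
$$
\frac1n\sum_v\ex\big\|\pr(\sigma_v\in\cdot\mid\D,W)-\pr(\sigma_v\in\cdot\mid\D)\big\|_1=O(\delta^{1/4}).
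$$
\end{lemma}
\begin{proof}
Let $J$ contain each bin with probability $\delta$, independently of everything else. By the chain rule,
\begin{align*}
\delta n\,g(\xi+\delta)\le H(\sigma_J\mid\D,J)&\le H(\sigma_J\mid\D,W,J)+H(W\mid\D)\\
&\le\delta\sum_vH(\sigma_v\mid\D,W)+n^{2/3}.
\end{align*}
Hence $\frac1n\sum_vI(\sigma_v;W\mid\D)\le\sqrt\delta+\delta$. Now apply Pinsker's inequality.
\end{proof}

The next lemma is a form of strong replica symmetry; compare Barbier and Panchenko~\cite{BP}.

\begin{lemma}\label{l:blank}
Fix $r$, and let $\xi$ be good. Choose $r$ distinct blank balls uniformly at random. The law of the joint posterior distribution of their colours is within $o(1)$, in the weak topology, of the law of $z_1\otimes\dots\otimes z_r$, where the $z_i$ are independent with law $\nu$.
\end{lemma}
\begin{proof}
Let $z_a(\D)$ be the posterior distribution of the colour of ball $a$. Apply Lemma~\ref{l:advice} for each $j<r$, with $W$ consisting of the first $j$ chosen balls and their colours. This shows that the joint posterior is a.a.s.\ within $o(1)$ of the product of its marginals.

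It remains to show that the empirical distribution of $z_a(\D)$ over the blank balls is concentrated about its mean $\nu$. Suppose not. Then there are a continuous function $\phi$ and $c>0$ with the following property along a subsequence. If $\hat\phi(\D)$ is the average of $\phi(z_a(\D))$ over the blank balls, then the event $E=\{\hat\phi>\ex\hat\phi+c\}$ has probability at least $c$.

Describe $(\sigma,\D)$ by one record for each bin and one for each test. The record of a bin lists its colours, whether it is open, and the observations of its untested balls. The record of a test lists its balls and outcome. We use the Hamming distance on records. The configuration can be generated from a uniform permutation of the balls and $O(n)$ independent variables, in such a way that a transposition, or a change of one variable, alters $O(1)$ records. By the usual exposure martingale, every 1-Lipschitz function has variance $O(n)$. So conditioning on $E$ changes its mean by $O(\sqrt n)$.

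By Kantorovich duality, we can therefore couple $(\sigma,\D)$ with a copy $(\sigma',\D')$ conditioned on $E$, at expected distance $O(\sqrt n)$. Then both $H(\D'\mid\D)$ and $H(\D\mid\D')$ are $O(\sqrt n\log n)$. Consequently, with errors that are $o(1)$ in expectation when averaged over the balls $a$,
$$
z_a(\D)\approx\pr(\sigma_a\in\cdot\mid\D,\D')\approx\pr(\sigma'_a\in\cdot\mid\D,\D')\approx z_a(\D').
$$
The first step is Lemma~\ref{l:advice}, and the second holds because $\sigma$ and $\sigma'$ nearly agree. The third is Lemma~\ref{l:advice} again, with the advice supplied only when $E$ occurs. Here we use that $E$ is determined by the data and has probability at least $c$.

It follows that $\ex|\hat\phi(\D)-\hat\phi(\D')|=o(1)$, contradicting the definition of $E$.
\end{proof}

We use the lemma as follows. Suppose that a bounded number of new observations are made, involving the old system only through some random blank balls. Their effect on the entropy, and on the posteriors of these balls, depends continuously on the old joint posterior of these balls. So, up to $o(1)$, it can be computed as though their colours were independent and had previously been observed only through $\nu$.

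\section{Entropy of the hidden colouring}\label{s:entropy}

Let $\HH(n,m,h,\xi)=H(\sigma\mid\D)$, extended to real $m$ by linear interpolation. In this section the value of $\xi$ in Theorem~\ref{t:general} is called $\xi_0$, and $V$ refers to this value. We first prove that for fixed $0<t_0<1$,
\begin{equation}\label{goal}
\HH(n,t_0dn/k,\zero,\xi_0)=\big(V(t_0,\zero)+o(1)\big)n.
\end{equation}
Take $t_1\in(t_0,1)$, and let $\xi$ be uniform on $[\xi_0,\xi_0+\eps]$, where $\eps>0$ is small and fixed. Then $\xi$ is a.a.s.\ good. Replacing $\xi_0$ by $\xi$ changes $\HH$ by $O(\eps n)$.

\subsection{The lower bound}

Choose $\beta$ small and $\Gamma$ a fine grid, so that for every $\rho^*\in\C$ there is $\rho\in\C'$ with
\begin{equation}\label{approx}
|\ip{\pi,\rho-\rho^*}|\le\eps\quad\mbox{for all }\pi\in\C.
\end{equation}
Put $\bar H(t,h)=\frac1n\ex_\xi\HH(n,tdn/k,h,\xi)$ on $[0,t_0]\times\C'$. This function is continuous and piecewise polynomial. Given $(t,h)$ with $t>0$, let $m$ be the integer with $m<tdn/k\le m+1$. Let $\nu=\nu(\xi)$ belong to the system $(n,m,h,\xi)$, and put $\bar\nu=\ex_\xi\nu$.

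Suppose that we choose a bounded number of untested balls at random and make them blank. The number of blank balls is concentrated, so the result is within $o(1)$ in total variation of choosing them among the balls that are already blank. Thus Lemma~\ref{l:blank} applies to these balls.

Take $k$ of them. Testing them gives the system with $m+1$ tests, and observing them through $h$ gives the system with $m$ tests. Hence, for good $\xi$,
$$
\HH(n,m+1,h,\xi)-\HH(n,m,h,\xi)=A(\nu)-k\ip{\nu,h}+o(1).
$$
Next, $\HH$ is affine in the channel used at each untested ball. So the derivative of $\HH(n,m,h,\xi)$ in the direction $\rho-h$ is
$$(1-t)dn\,\big(\ip{\nu,\rho-h}+o(1)\big).$$
The same expression holds with $m+1$ tests, as is seen by choosing $k+1$ balls and testing $k$ of them. For values of $\xi$ that are not good, the two quantities are $O(1)$ and $O(n)$ respectively.

Combining these, the right derivative of $\bar H$ along the path~\eqref{move} at $\delta=0$ is
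\begin{equation}\label{dH}
d\Big(\ip{\bar\nu,\rho}-\frac1k\ex_\xi A(\nu)\Big)+o(1)\le d\Big(\ip{\bar\nu,\rho}-\frac1kA(\bar\nu)\Big)+o(1),
\end{equation}
by Lemma~\ref{l:order}(ii). The error is uniform in $t$ and in $h,\rho\in\C'$.

Now fix a large $n$. The upper semicontinuous function $V-\bar H-3d\eps t$ attains its maximum on $[0,t_0]\times\C'$ at some point $(t,h)$. We claim that $t=0$. Otherwise, take $\pi$ from Lemma~\ref{l:move} and set
$$
\rho^*=\int_0^1\sT\big((1-s)\pi+s\bar\nu\big)\,ds .
$$
By~\eqref{chain}, $\frac1k\big(A(\bar\nu)-A(\pi)\big)=\ip{\bar\nu-\pi,\rho^*}$. Choose $\rho$ as in~\eqref{approx}. By Lemma~\ref{l:move} and~\eqref{dH}, the lower right derivative of $V-\bar H-3d\eps t$ along~\eqref{move} is at least
$$
d\ip{\bar\nu-\pi,\rho^*-\rho}+3d\eps-o(1)\ge d\eps-o(1)>0.
$$
The path stays in $[0,t_0]\times\C'$, so this contradicts maximality.

At $t=0$ the bins are independent, so $V(0,h)=\Psi(h)=\bar H(0,h)+O(\eps)$. Therefore $\bar H(t_0,\zero)\ge V(t_0,\zero)-O(\eps)$, which is the lower bound in~\eqref{goal}.

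\subsection{The upper bound}

Now let $\beta=1$ and $h=\zero$, and omit $h$ and $\xi$ from the notation. Put $a=t_0d/k$ and $m_0=\lfloor an\rfloor-d$. Let $\xi$ be good for the system $(n,m_0)$, with channel $\nu$. By Lemma~\ref{l:blank}, for bounded $i\ge0$,
$$
\HH(n,m_0+i)=\HH(n,m_0)+i\alpha+o(1),\qquad\alpha=A(\nu)-k\ip{\nu,\zero}.
$$

Consider the system $(n+1,m_0+i)$ with $i\ge d$ bounded. Up to $o(1)$ in total variation, the balls of the last bin are tested independently with probability $t_0$, and in distinct tests. Given that $j$ of them are tested, the system arises from $(n,m_0)$ by adding $i-j$ ordinary tests, the new bin, and its $j$ tests, all using random blank balls.

Apply Lemma~\ref{l:blank}, and use the chain rule to expose the colours of the new bin first. Averaged over the set of its tested balls, the new bin contributes $\Psi(t_0\sT\nu+(1-t_0)\zero)$ to the entropy. Each of its tests then contributes
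$$A(\nu)-\ip{\nu,\sT\nu}-(k-1)\ip{\nu,\zero}=\alpha+\ip{\nu,\zero-\sT\nu}.$$
Since $\ex j=t_0d+o(1)$, we obtain
\begin{align*}
\HH(n+1,a(n+1))-\HH(n,an)&=\Psi\big(t_0\sT\nu+(1-t_0)\zero\big)+a\alpha+t_0d\ip{\nu,\zero-\sT\nu}+o(1)\\
&=\F_{t_0,\zero}(\nu)+o(1),
\end{align*}
where $\F$, and $S$ below, are taken at $\xi$. For any $\xi$, good or not, this increment is $O(1)$.

Next we compute, in two ways, the channel at a random blank ball of the system with $n+1$ bins. By Lemma~\ref{l:blank} with one further ball, it is $\nu+o(1)$. By symmetry, it is also the channel at the first ball of the last bin, given that this ball is blank, and that is $S_{t_0,\zero}\nu+o(1)$. So $\nu$ is within $o(1)$ of $S_{t_0,\zero}\nu$.

By compactness, for every $\eta>0$ it follows that $\F_{t_0,\zero}(\nu)\le V(t_0,\zero)+\eta$, provided that $\eps$ is small and $n$ is large. Averaging the increments over $\xi$ and summing over $n$ gives the upper bound in~\eqref{goal}.

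\begin{proof}[Proof of Theorem~\ref{t:general}]
One test changes the entropy by $O(1)$. So, by~\eqref{goal}, it suffices to show that $V(t_0,\zero)\to V(1,\zero)$ as $t_0\uparrow1$. One inequality is upper semicontinuity. The other is Lemma~\ref{l:move} with $t=1$ and $\rho=\zero$.
\end{proof}

\section{From tests to coloured pairings}\label{s:pairings}

A \emph{pairing} is a perfect matching of the $dn$ balls. It defines a $d$-regular multigraph on the bins. A \emph{switching} replaces two pairs by two other pairs on the same four balls. We use the following standard facts (see~\cite{W99} for the first two).
\begin{enumerate}[(F1)]
\item A uniform pairing is simple with probability bounded away from 0, and then its graph has law $U_n$.
\item Let $f$ be a function of independent uniform perfect matchings with $N$ pairs in all, which changes by at most 1 under a switching. Then $\ex e^{s(f-\ex f)}\le e^{s^2N/2}$ for all $s$.
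\item Uniform perfect matchings of two sets with symmetric difference of size $\ell$ can be coupled to differ in $O(\ell)$ pairs. Pairings that differ in $\ell$ pairs are at most $\ell$ switchings apart.
\end{enumerate}
For (F3), insert or delete two points at a time, and correct one pair at a time. We also use the entropy inequality
\begin{equation}\label{ent}
\ex_P\,\phi\le D(P\|P')+\log\ex_{P'}e^{\phi}.
\end{equation}

In this section $\mu$ is a fixed positive exchangeable law on $[q]^d$ with uniform marginals, and no bins are opened. Put
$$c(\mu)=d\log q-H(\mu),\qquad L=\max\log(1/\mu).$$
A \emph{coloured pairing} $(G,x)$ is a pairing with a $q$-colouring of the balls that is constant on pairs. Let $R$ be the uniform law on coloured pairings. To define a second law $P^*$, colour the bins independently by $\mu$, condition on all colour classes being even, and match each class uniformly. As $\mu$ is positive, the conditioning event has probability bounded away from 0.

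Let $\hat x$ be the empirical distribution of the colours. Since $(2j-1)!!=\Theta((2j/e)^j)$,
\begin{equation}\label{energy}
\log\frac{P^*(G,x)}{R(G,x)}={\cal E}(x)+O(1),\qquad{\cal E}(x)=\sum_v\log\big(q^d\mu(x_v)\big)+N\big(H(\hat x)-\log q\big).
\end{equation}
Let $\zeta(G)$ be the logarithm of the average of $e^{{\cal E}(x)}$ over the colourings of $G$. Then $\log(P^*(G)/R(G))=\zeta(G)+O(1)$. A switching changes $\zeta$ by at most $4L$, since the colours of the two old pairs can be passed to the two new ones. Write $\ex^*$ for expectation under $P^*$.

In the next lemma $\Pi$ is an auxiliary variable, possibly constant. We extend $R$ and $P^*$ to it using one and the same conditional law of $\Pi$ given $G$.

\begin{lemma}\label{l:transfer}
Let $(G,x,\Pi)$ have law $P$. Suppose that the empirical distribution of the vectors $x_v$ tends to $\mu$ in probability, and that $D(P\|R)\le(c(\mu)+\eps+o(1))n$. Then, with $C$ depending only on $d$:
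\begin{enumerate}[(i)]
\item $\ex|f(G)-\ex^*f|\le(C\sqrt\eps+o(1))n$ for every multigraph parameter $f$ that changes by at most 1 under a switching;
\item $\displaystyle\ex\Big|\log\frac{P(G,\Pi)}{R(G,\Pi)}-\ex^*\zeta\Big|\le\big(\eps+4CL\sqrt\eps+o(1)\big)n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\ex\,{\cal E}(x)=c(\mu)n+o(n)$, so $D(P\|P^*)\le\eps n+o(n)$ by~\eqref{energy}. Put $\bar f(x)=\ex^*(f\mid x)$. By (F2) and~\eqref{ent}, for every $s>0$,
$$s\,\ex|f-\bar f|\le D(P\|P^*)+\log2+s^2N/2.$$
Two colourings whose empirical distributions differ by $o(1)$ agree on all but $o(n)$ balls, after the bins are permuted. So (F3) shows that $\bar f(x)=\ex^*f+o(n)$ a.a.s. The range of $f$ has length at most $N$, and (i) follows by optimising $s$.

For (ii), apply (i) to $\zeta/4L$. It remains to note that $\ex|\log(P(G,\Pi)/P^*(G,\Pi))|\le D(P\|P^*)+2$, because the negative part of a log-likelihood ratio has mean at most 1.
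\end{proof}

\begin{lemma}\label{l:pair}
$\ex^*\zeta=(\Phi(\mu)+o(1))n$.
\end{lemma}
\begin{proof}
Let $k$ be large and even, and use the following test. Among the perfect matchings of its $k$ balls with the most monochromatic pairs, it picks one, $M$, uniformly. It reports $M$, together with the positions and colours of the at most $q$ balls in pairs that are not monochromatic. This second part of the report has entropy $O(\log k)$. By Stirling's formula, for independent uniform inputs $X=(X_1,\dots,X_k)$,
\begin{equation}\label{IM}
I(X;M)=\tfrac k2\log q+o(k).
\end{equation}
Write $A_k,\sT_k$ for the maps belonging to this test, and $V_k$ for the maximum in Theorem~\ref{t:general}. We first show that
\begin{equation}\label{Vk}
V_k\to V^*:=\max_{\pi=\sB\pi}\Big\{\Psi(\pi)-\frac d2\ip{\pi,\pi}\Big\}.
\end{equation}

Given $M$, the colours $X_e$ of each pair $e\in M$ are asymptotically equal and uniform. By~\eqref{IM}, the quantity $\theta=\sum_eH(X_e\mid M)-H(X\mid M)$ is therefore $o(k)$. Let $Y$ be the vector of outputs of $\pi$. Since $I(X;Y\mid M)\le\sum_eI(X_e;Y_e\mid M)$, we have
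$$0\le\sum_eH(X_e\mid Y_e,M)-H(X\mid Y,M)\le\theta.$$
Hence, uniformly in $\pi$,
\begin{equation}\label{Ak}
A_k(\pi)/k\to\tfrac12\ip{\pi,\pi}.
\end{equation}
Also $\sT_k\pi\succeq\pi$, because either the first ball has a partner of the same colour, or its colour is reported.

Suppose that $\pi_k\to\pi$, where $\pi$ is supported on positive distributions. We claim that $\sT_k\pi_k\to\pi$. By~\eqref{chain} and the monotonicity of $\sT_k$,
$$
\frac1k\Big(A_k(\pi_k)-A_k\big((1-s)\pi_k+s\one\big)\Big)\le s\ip{\pi_k,\sT_k\pi_k}.
$$
Let $k\to\infty$ and then $s\to0$, using~\eqref{Ak}. We find that every limit point $\hat\pi$ of $\sT_k\pi_k$ satisfies $\ip{\pi,\hat\pi}\ge\ip{\pi,\pi}$, as well as $\hat\pi\succeq\pi$. So, in the presence of an independent output of $\pi$, degrading $\hat\pi$ to $\pi$ does not change the posterior. The likelihoods of that independent output are positive and can be divided out. Thus $\hat\pi=\pi$, as claimed.

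Every channel $\sB\rho$ is supported on distributions with all entries at least $\min\mu$. The claim and~\eqref{Ak} now give $\limsup V_k\le V^*$, by passing to a limit of maximisers. Conversely, if $\pi=\sB\pi$ then $\sB\sT_k\pi\succeq\pi$. So Lemma~\ref{l:flow}, the claim and~\eqref{Ak} give $\liminf V_k\ge V^*$. This proves~\eqref{Vk}.

Now let $k\to\infty$ so slowly with $n$ that Theorem~\ref{t:general} yields $H(\sigma\mid\D)=(V^*+o(1))n$. Let $\Pi$ be the partition into tested tuples, with the fewer than $k$ remaining balls forming one more part. Let $G$ be the union of the matchings $M$ and a uniform matching of the last part. Under $R$, we take $\Pi$ uniform and $G$ uniform within its parts. Then $H(\sigma\mid G,\Pi)=(V^*+o(1))n$, and by~\eqref{IM},
\begin{equation}\label{DG}
\ex\log\frac{P(G,\Pi)}{R(G,\Pi)}=N\log q-I(\sigma;G,\Pi)+o(n)=\Big(\frac d2\log q-H(\mu)+V^*+o(1)\Big)n.
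\end{equation}

Let $x$ give each pair of $G$ the $\sigma$-colour of its first ball. Then $x$ and $\sigma$ differ on $o(n)$ balls, so $H(x\mid G,\Pi)=(V^*+o(1))n$. Adding $N\log q-H(x\mid G,\Pi)$ to~\eqref{DG} gives $D(P\|R)=(c(\mu)+o(1))n$. Hence Lemma~\ref{l:transfer}(ii) applies with $\eps=0$, and $\ex^*\zeta$ also equals the right side of~\eqref{DG}.

Finally, let $\pi=\sB\pi$ and $i=I(X_1;Y_1)$. The sum in~\eqref{Phi} equals $di-H(\mu)+\Psi(\pi)$, and
$$I(Y_d;Y_1,\dots,Y_{d-1})=2i-\log q+\ip{\pi,\pi}.$$
So $\Phi(\mu)=\frac d2\log q-H(\mu)+V^*$.
\end{proof}

\section{The final graph of the $d$-process}\label{s:process}

Condition on saturation. Turn $\Gf$ into a pairing $G$ by assigning the edges at each vertex to its $d$ balls at random, and give the $s$th edge the colour $\lceil qs/N\rceil$. Let $P$ be the law of the resulting coloured pairing $(G,x)$. We verify the hypotheses of Lemma~\ref{l:transfer}.

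Put $Q(\tau)=\pr({\rm Po}(\tau)<d)$. The vector $(\tau_1,\dots,\tau_d)$ has density $e^{-\max\tau_i}/d!$, and each coordinate has density $\lambda=Q/d$. So the vector of $u_i=\Lambda(\tau_i)$ has uniform marginals and density
$$
w(u)=\frac{e^{-\max\tau_i}}{d!\prod_i\lambda(\tau_i)}.
$$
Let
$$c=\ex\log w(u)=-d-\log d!-d\,\ex\log\lambda(\tau_1).$$

\begin{lemma}\label{l:process}
For fixed $q$, the empirical distribution of the $x_v$ tends to $\mu_q$ in probability, and $D(P\|R)\le(c+o(1))n$.
\end{lemma}
\begin{proof}
We use the bin $d$-process of~\cite{RW23}. Balls fall independently and uniformly into $n$ bins, one for each vertex. Those falling at vertices of degree below $d$ are paired off consecutively. A pair becomes an edge unless it would form a loop or a repeated edge, in which case its balls are discarded as \emph{bad}. This generates the $d$-process, and the expected number of bad balls is $O(\log n)$~\cite[Lemmas 1.8 and 2.3]{RW23}.

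Let the balls arrive at the bins in independent Poisson processes of rate 1. If the process saturates, then the edges at a vertex with no bad ball come from its first $d$ arrivals. By the law of large numbers, a.a.s.\ and uniformly in $\tau$, at time $\tau$ there are $N\Lambda(\tau)+o(n)$ edges and $nQ(\tau)+o(n)$ vertices of degree below $d$. The first assertion follows by another application of the law of large numbers.

After $s<N$ edges, let $n_s$ be the number of vertices of degree below $d$, and $Z_s$ the number of available edges. Then $2(N-s)/d\le n_s\le2(N-s)$, and $1\le Z_s=\binom{n_s}2-O(n_s)$. Compare the pairing, ordered by arrival, with a uniform ordered pairing. The log-likelihood ratio is
$$
-n\log d!+\sum_{s<N}\log\Big(\tbinom{2(N-s)}2\Big/Z_s\Big)+o(1).
$$
The terms of the sum are bounded. So the expectation of this expression is
$$
-n\log d!+dn\int_0^1\log\frac{1-u}{\lambda(\Lambda^{-1}(u))}\,du+o(n)=cn+o(n).
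$$
Replacing the order by the colours cannot increase relative entropy. A uniform ordered pairing then has law $R$ conditioned on colour class sizes that are as equal as possible, an event of probability $n^{-O(1)}$. The second assertion follows.
\end{proof}

\begin{lemma}\label{l:disc}
For $\mu=\mu_q$ we have $L=O(\log q)$ and $c-c(\mu_q)=O(q^{-1}\log q)$.
\end{lemma}
\begin{proof}
We have $0\le-Q'/Q\le1$, and $1-\Lambda(\tau)=\frac1d\ex(d-{\rm Po}(\tau))_+\le d\lambda(\tau)$. Hence $\log w$ is $2d$-Lipschitz in each of the variables $y(u_i)=-\log(1-u_i)$.

The number $q^d\mu_q(x)$ is the average of $w$ over a cube of side $1/q$. By Jensen's inequality, its logarithm is at least the average of $\log w$ over that cube. This gives $L=O(\log q)$. It also gives
$$c-c(\mu_q)\le2d^2\,\ex|y(u_1)-y(u_1')|,$$
where $u_1'$ is an independent uniform point of the interval $((j-1)/q,j/q]$ containing $u_1$. The $j$th interval contributes at most $1/(q(q-j))$ to this expectation if $j<q$, and $1/q$ if $j=q$.
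\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By the last two lemmas, Lemma~\ref{l:transfer} applies with $\eps=O(q^{-1}\log q)$ and constant $\Pi$. By (F1), $\log(P(G)/R(G))=\log(P_n(G)/U_n(G))+O(1)$. With Lemma~\ref{l:pair}, we get
$$
\limsup_{n\to\infty}\ex\Big|\frac1n\log\frac{P_n(G)}{U_n(G)}-\Phi(\mu_q)\Big|=O(q^{-1/2}\log^{3/2}q).
$$
This holds for every $q$. So $\Phi(\mu_q)$ is a Cauchy sequence, and all the assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Part (i) holds because, under $P_n$, a.a.s.\ $P_n(G)/U_n(G)=e^{(\Phi_d+o(1))n}$.

For (ii), let $f$ be 1-Lipschitz for the distance $|G\triangle G'|$, and extend it to multigraphs with the same constant. By (F1), (F2) and~\eqref{ent}, its means under $P_n$ and $U_n$ are both within $o(n)$ of its mean for a uniform pairing, uniformly in $f$. Kantorovich duality gives the coupling.

For (iii), Lemmas~\ref{l:transfer}(i) and~\ref{l:pair} show that, for a large fixed $q$, the mean of $\zeta$ under $P_n$ is at least $\Phi_dn/2$. Under $U_n$ it is at most $O(1)$, by Jensen's inequality. Since $|\zeta(G)-\zeta(G')|=O(|G\triangle G'|)$, (iii) follows.

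For $d=2$ the expression in~\eqref{Phi} is identically zero. For large $d$, let $E_i$ be the indicator of $\tau_i>3d/2$. Put $J=\sum_iE_i$ and $b=\ex J/d$. As in Lemma~\ref{l:process}, the last $\lfloor bN\rfloor$ edges of $\Gf$ a.a.s.\ form a spanning subgraph whose degree distribution tends to the law of $J$. In a uniform pairing, the expected number of such subgraphs is
\begin{equation}\label{first}
\exp\Big(n\Big(H(E_1,\dots,E_d)-\frac d2H(E_1)+o(1)\Big)\Big).
\end{equation}
Here the first term counts the sets of balls, and the second accounts for the probability that such a set is matched within itself.

Now $J$ is distributed as $(d-{\rm Po}(3d/2))_+$. So $\theta=\pr(J>0)=e^{-\Theta(d)}$, and $\ex(J\mid J>0)\to3$ as $d\to\infty$. Therefore $\frac d2H(E_1)\sim\frac32\theta\log(1/\theta)$, whereas $H(E_1,\dots,E_d)\le\theta\log(1/\theta)+O(\theta\log d)$. Thus~\eqref{first} is exponentially small, and $\Phi_d>0$ by (i).
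\end{proof}

\subsection{Concave parameters}

We place $P^*$ between one uniform pairing and a disjoint union of several, using the edge-by-edge interpolation of~\cite{BGT,Sal}. A similar comparison for spin glasses appears in~\cite{BS}, and a related description of the local structure of $\Gf$ by vertex types appears in~\cite{RSW}.

\begin{proof}[Proof of Theorem~\ref{t:concave}]
By Lemma~\ref{l:transfer}(i), with $q\to\infty$, it suffices to show that $\ex^*f=(f_d+o(1))n$ for each $\mu_q$.

Given the $(d+1)$st point of the Poisson process, the $\tau_i$ are independent and identically distributed. So $\mu_q$ is a mixture of product laws, and by Carath\'eodory's theorem it is a finite mixture $\sum_a\alpha_a\theta_a^{\otimes d}$. Give each bin its \emph{type} $a$ in this mixture, and put
$$M_{ab}=q\sum_{j\in[q]}\alpha_a\theta_a(j)\,\alpha_b\theta_b(j).$$
Under $P^*$, the proportion of ordered pairs of $G$ joining types $a$ and $b$ tends to $M_{ab}$. Given the types and these proportions, $G$ is uniform, by symmetry.

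The matrix $M$ is the law of two types that are conditionally independent given a uniform colour. Thus it has marginals $\alpha$, and Jensen's inequality shows that both $M-\alpha\alpha^{\top}$ and ${\rm diag}(\alpha)-M$ are positive semidefinite.

Fix $\eta>0$, and fix a typical assignment of types. Let $M'$ be any symmetric law with marginals $\alpha$. Add $\lfloor(1-\eta)N\rfloor$ pairs one at a time, each with types drawn independently from $M'$ and with random unused balls of those types. Let $F(M')$ be the expected value of $f$ for the resulting multigraph. Apart from an exponentially unlikely event, $\Omega(n)$ balls of each type remain unused.

Suppose that $M''-M'$ is positive semidefinite, and change the law of one pair from $M'$ to $M''$. We may add this pair last. Let $z_a$ be the distribution of the bin of a random unused ball of type $a$. The conditional expectation of $f$ changes by
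$$\sum_{a,b}(M''-M')_{ab}\,z_a^{\top}\Delta z_b+O(1/n).$$
The matrix $M''-M'$ has zero row sums, so it is a sum of matrices $gg^{\top}$ with $\sum_ag_a=0$. By concavity, the displayed sum is nonpositive. Changing all the pairs in turn, we obtain
$$F({\rm diag}(\alpha))-o(n)\le F(M)\le F(\alpha\alpha^{\top})+o(n).$$

Adding or deleting a pair changes $f$ by $O(1)$. So, up to $O(\eta n)$, the middle term is $\ex^*f$. To the same accuracy, the right side is the mean of $f$ for a uniform pairing, and the left side is its mean for a disjoint union of uniform pairings, one on each type. Both of these are $(f_d+o(1))n$. Now let $\eta\to0$.
\end{proof}

\section{The sparse block model}\label{s:sbm}

\begin{proof}[Proof of Theorem~\ref{t:sbm}]
In this proof $d$ is a large even auxiliary parameter, and implicit constants depend only on $p$ and $K$. Use the hidden colouring model in which all balls of a bin have the same colour, with law $p$. Take $k=2$ and a test that succeeds on input $(x,y)$ with probability $K(x,y)/d$. The tests form a uniform pairing $G_0$. Let $G'$ be the multigraph of successful tests, so that $\D=(G_0,G')$ when $\xi=0$.

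We first show that, for large $n$,
\begin{equation}\label{sbm1}
I(\sigma;G_0,G')=I(\sigma;G)+O(n/\sqrt d).
\end{equation}
Put
$$
{\cal L}(G,s)=\sum_{uv\in G}\log K(s_u,s_v)-\frac1{2n}\sum_{u,v}K(s_u,s_v),\qquad f(G,\sigma)={\cal L}(G,\sigma)-\log\ex_s\,e^{{\cal L}(G,s)},
$$
where $s$ has law $p^{\otimes n}$. In the block model, the log-likelihood of $s$ is ${\cal L}(G,s)$, up to a term independent of $s$ and an error $O(1+e(G)/n)$. Hence $I(\sigma;G)=\ex f(G,\sigma)+O(1)$.

In the tested model, the failed tests contribute $-\frac1d\sum_{uv\in G_0}K(s_u,s_v)+O((n+e(G'))/d)$ to the log-likelihood. By (F2) and a union bound over $s$,
$$
\ex\max_s\Big|\frac1d\sum_{uv\in G_0}K(s_u,s_v)-\frac1{2n}\sum_{u,v}K(s_u,s_v)\Big|=O(n/\sqrt d).
$$
So $I(\sigma;G_0,G')=\ex f(G',\sigma)+O(n/\sqrt d)$.

Up to $O(1)$ edges in expectation, $G$ is obtained by applying the same tests to a multigraph with ${\rm Po}(dn/2)$ uniformly random edges. Given its degrees, that multigraph is a uniform pairing. By (F3), it can be coupled with $G_0$ to differ in $O(n\sqrt d)$ edges in expectation. Using common outcomes on common edges, we get $\ex|G\triangle G'|=O(n/\sqrt d)$. One edge changes $f$ by $O(1)$, so~\eqref{sbm1} follows.

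It remains to let $d\to\infty$ in Theorem~\ref{t:general}. The channel $\sB\sT\pi$ reports $d-1$ outcomes, each with an output $z_i$ of $\pi$. On input $x$, the number of successes is ${\rm Bin}(d-1,(Kp)(x)/d)$. The failures contribute $\prod_i(1-(Kz_i)(y)/d)$ to the likelihood of $y$, and this tends in probability to $e^{-(Kp)(y)}$. Hence, uniformly in $\pi$,
$$\sB\sT\pi\to\sK\pi\quad\mbox{and}\quad\Psi(\sT\pi)\to H(X\mid Y^{\sK\pi}).$$

If the two inputs of a test are observed through $\pi$ and $\rho$, then the conditional entropy of its outcome $Z$ is $C_d-\kappa(\pi,\rho)/d+O(d^{-2})$, where $C_d$ does not depend on $\pi$ or $\rho$. Therefore, uniformly in $\pi$,
\begin{align*}
\frac d2A(\pi)-d\ip{\pi,\sT\pi}&=d\,I(X_1;Z\mid Y_1,Y_2)-\frac d2I(X_1,X_2;Z\mid Y_1,Y_2)\\
&\to-\tfrac12\kappa(\one,\one)+\kappa(\one,\pi)-\tfrac12\kappa(\pi,\pi).
\end{align*}
Let $V_{d,\xi}$ be the maximum in Theorem~\ref{t:general}, and $I^*$ the minimum in Theorem~\ref{t:sbm}. By compactness, $\limsup_dV_{d,0}\le H(p)-I^*$.

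For the converse, let $\pi=\sK\pi$ attain $I^*$. For bounded $\lambda$, uniformly in $j$,
$$\pr({\rm Bin}(d-1,\lambda/d)=j)\le(1+O(1/d))\,\pr({\rm Po}(\lambda)=j).$$
Take $\xi=C/d$ with $C$ large. Then, for every input, the Poisson number of children is a mixture in which the binomial law has weight $1-\xi$. We can thus simulate $\sK\pi$ by using the successful tests when the bin is closed, and by generating the remaining part of the mixture from the input when it is open. So $\sB\sT\pi\succeq\sK\pi=\pi$ at this value of $\xi$.

Lemma~\ref{l:flow} now gives $V_{d,\xi}\ge H(p)-I^*-o(1)$ as $d\to\infty$. Opening bins cannot increase entropy, so $V_{d,0}\ge V_{d,\xi}$ by Theorem~\ref{t:general}. Hence $V_{d,0}\to H(p)-I^*$, and~\eqref{sbm1} completes the proof.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{t:main} reduces the comparison of $P_n$ and $U_n$ on the exponential scale to a problem about $d$ Poisson points. We have not evaluated~\eqref{Phi} numerically, and we do not decide the contiguity conjecture for any $3\le d\le30$. By Theorem~\ref{t:main}, the condition $\Phi_d=0$ is necessary for contiguity.

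\begin{problem}
For which $d$ is $\Phi_d=0$? Are $P_n$ and $U_n$ contiguous for all these $d$?
\end{problem}

The answer need not be $d\le30$. Cycle counts reflect the stability of the constant channel, whereas the maximum in~\eqref{Phi} may be attained far from it. Lemma~\ref{l:flow} may help in a computation, since it gives a lower bound from any channel that is comparable with its image, without locating a fixed point.

\end{document}
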